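\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{definition}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Pro}[equation]{Proposition}
\numberwithin{equation}{section}
\def\RR{{\mathbf R}}
\def\SS{{\mathbf S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cD}{{\mathcal D}}

\title[Generic extinction and optimal stability]{Generic extinction under mean curvature flow and optimal stability for the entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension, a generic mean curvature flow of closed hypersurfaces can disappear only through round spheres and cylinders of multiplicity one. Nothing is assumed about entropy or multiplicity. The reason is that the level set function has zero time derivative at every other singularity. We use the same estimates to show that entropy below that of $\SS^{n-1}\times\RR$ forces a lower area bound at every scale. We then find the optimal rate at which a hypersurface becomes round as its entropy tends to the minimum.
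\end{abstract}

\maketitle

\section{Introduction}

The Gaussian areas and the entropy of a hypersurface $M\subset\RR^{n+1}$ are
\[
F_{x_0,t_0}(M)=(4\pi t_0)^{-\frac n2}\int_M e^{-\frac{|x-x_0|^2}{4t_0}},\qquad \lambda(M)=\sup_{x_0,t_0}F_{x_0,t_0}(M).
\]
Singularities of mean curvature flow (``MCF'') are modeled on self-shrinkers, the critical points of $F=F_{0,1}$. By Huisken's monotonicity formula, their entropy is at most that of the initial hypersurface. The simplest ones are the cylinders $\SS^j\times\RR^{n-j}$, whose entropies satisfy $2>\lambda(\SS^1)>\lambda(\SS^2)>\dots>1$ \cite{St}.

Colding, Ilmanen, Minicozzi and White \cite{CIMW} proved that $\SS^n$ has the least entropy of all closed self-shrinkers. Bernstein and Wang \cite{BW1} and Zhu \cite{Z} extended the bound to all closed hypersurfaces. The heuristic behind \cite{CIMW} is dynamical. A closed hypersurface must disappear under the flow, and only cylinders are stable \cite{CM1}, so after a perturbation it should disappear through a cylinder. This is part of Huisken's conjecture that generic flows have only cylindrical singularities. The conjecture holds in $\RR^3$ \cite{CCMS,BK}. Chodosh, Mantoulidis and Schulze \cite{CMS} proved it in $\RR^4$ and $\RR^5$ when $\lambda\le2$, and in $\RR^6$ when $\lambda\le\lambda(\SS^1)$. In general, one has to face higher multiplicity, singular self-shrinkers and large singular sets. We prove the statement about disappearance without any restriction.

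Let $M_s$, $|s|<3$, smoothly foliate a collar of the boundary $M_0$ of a bounded smooth domain, with $s$ increasing outward. Let $u_0$ be a smooth nondecreasing function of $s$ that equals $s$ for $|s|\le1$ and $\pm2$ near $s=\pm3$, extended by constants. Let $u(x,t)$ be the viscosity solution of the level set equation with initial data $u_0$ \cite{ES}. For $|s|<1$, the set
\[
\cT_s=\{u=s\}\subset\RR^{n+1}\times[0,\infty)
\]
is the level set flow of $M_s$. Call $s$ \emph{ordinary} if it is not the value of $u$ at a local extremum in $\{t>0\}$. Each such value is the maximum or minimum of $u$ on a rational ball, so all but countably many $s$ are ordinary. We say that a point $X\in\cT_s$ with $t>0$ is
\begin{itemize}
\item \emph{regular} if $\cT_s$ is a smooth MCF in a full spacetime neighborhood of $X$;
\item \emph{round} if every sequence of parabolic blow ups of $\cT_s$ at $X$ has a subsequence that converges smoothly on $\{t<0\}$, as a single sheet, to a shrinking $\SS^j\times\RR^{n-j}$ with $1\le j\le n$;
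\item \emph{terminal} if it is a local maximum, not necessarily strict, of $t$ on $\cT_s$.
\end{itemize}
All points at the extinction time of the flow, or of any piece that has split off, are terminal.

\begin{Thm}\label{t:ext}
For every $n\ge1$ and almost every $s\in(-1,1)$, every terminal point of $\cT_s$ is round.
\end{Thm}

This follows from a statement about all singularities.

\begin{Thm}\label{t:der}
Let $s\in(-1,1)$ be ordinary and let $X=(x,t)\in\cT_s$, $t>0$, be a point that is not regular. If
\begin{equation}\label{e:speed}
\limsup_{(x',t'),\,(x',t'')\to X}\frac{|u(x',t')-u(x',t'')|}{|t'-t''|}>0,
\end{equation}
then $X$ is round and $F_{x,t}(M_s)\ge\lambda(\SS^n)$.
\end{Thm}

The estimates behind these theorems also control the geometry of individual hypersurfaces. The threshold in \cite{CIMW} for a closed self-shrinker to be a sphere is the entropy of $\SS^{n-1}\times\RR$, at least for $n>2$. The same number is the exact threshold for a lower area bound.

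\begin{Thm}\label{t:area}
Given $n\ge2$ and $\Lambda<\lambda(\SS^{n-1})$, there is $c>0$ with the following property. If $M\subset\RR^{n+1}$ is a closed connected hypersurface with $\lambda(M)\le\Lambda$, then
\[
|M\cap B_r(x)|\ge c\,r^n\qquad\text{for all }x\in M\text{ and }r\le\operatorname{diam}M.
\]
\end{Thm}

Thin tubes around a fixed circle have entropy tending to $\lambda(\SS^{n-1})$ and area tending to zero, so the threshold cannot be raised.

Let $d(M)$ be the infimum, over round spheres $S$, of the Hausdorff distance from $M$ to $S$ divided by the radius of $S$. For closed connected $M$, it is known that
\begin{equation}\label{e:wang}
d(M)\to0\quad\text{as}\quad\lambda(M)\to\lambda(\SS^n).
\end{equation}
This is due to Bernstein and Wang \cite{BW2} for $n=2$, with an explicit but not optimal rate, and to S. Wang \cite{Wa} for all $n$. We find the optimal rate.

\begin{Thm}\label{t:stab}
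Given $n\ge2$, there are $\delta_0>0$ and $C$ with the following property. If $M\subset\RR^{n+1}$ is a closed connected hypersurface and $\delta=\lambda(M)-\lambda(\SS^n)\in(0,\delta_0]$, then
\[
d(M)\le C\,\delta^{1/n}\quad(n\ge3),\qquad d(M)\le C\sqrt{\delta\log(1/\delta)}\quad(n=2).
\]
Both rates are optimal.
\end{Thm}

The idea is that the foliation provides a positive Jacobi field $\varphi$, essentially $|\nabla u|^{-1}$, which bounds the curvature. The ratio of the mean curvature to $\varphi$ is $u_t$. Where this ratio is not small, a maximum principle carries it back to larger scales, and there it forces a mean convex self-shrinker. No other self-shrinker has to be analyzed. Extinction times are monotone in $s$, hence differentiable almost everywhere, and this gives \eqref{e:speed}.

Several ingredients are borrowed. The bound for the curvature by a Jacobi field is used in \cite{CIMW}, and noncollapsing relative to a Jacobi field is due to Andrews \cite{A}. Colding and Minicozzi \cite{CM2} use $|\nabla u|^{-1}$ in their study of the level set equation in $\RR^3$. Nested families of flows are central in \cite{CCMS,CMS}. Lemma \ref{l:reg} is an analog of the curvature estimate of Haslhofer and Kleiner \cite{HK} for mean convex flows. The Morse theory in Section \ref{s:low} is in the spirit of White \cite{W3}, and the use of disappearing limit flows there follows \cite{BW1,BW2,Wa}. Section \ref{s:stab} adapts arguments of Fuglede \cite{F} and Fusco and Julin \cite{FJ} for the isoperimetric inequality.

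We do not prove the whole of Huisken's conjecture. Theorem \ref{t:ext} says nothing about singularities through which the flow continues. We also do not answer the question in \cite{CIMW} of which self-shrinker has the third least entropy.

\section{Approximation by graphs}

Set $m=n+1$ and let $e_y$ be the last coordinate vector of $\RR^{m+1}$. We choose signs so that a MCF with unit normal $\nu$ has velocity $H\nu$, with $H=\operatorname{tr}A$. A \emph{Jacobi field} is a solution of
\[
\partial_tJ=\Delta J+|A|^2J.
\]
The function $H$ and the components of $\nu$ are Jacobi fields. The tensor $A$ satisfies the same equation with the covariant time derivative; see \cite{CIMW}.

Fix $\Lambda_0$. A smooth MCF $N_t$ of connected properly embedded hypersurfaces in $\RR^{m+1}$ is \emph{admissible} if $\lambda(N_t)\le\Lambda_0$ and some constant multiple $\varphi$ of $\langle\nu,e_y\rangle$ is positive and satisfies
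\begin{equation}\label{e:two}
2\,|\langle q-p,\nu(p)\rangle|\le\varphi(p)\,|q-p|^2\qquad\text{for all }p,q\in N_t.
\end{equation}
We write
\[
v=1/\varphi,\qquad B=vA,\qquad w=\operatorname{tr}B=H/\varphi.
\]
By \eqref{e:two}, the eigenvalues of $B$ lie in $[-1,1]$. Admissibility is preserved by translations and parabolic dilations, with $v$ scaling as a length. For $X=(p,t)$, let $\Theta(X,r)=F_{p,r^2}(N_{t-r^2})$, which is nondecreasing in $r$, and let $P(X,r)=\overline B_r(p)\times[t-r^2,t]$.

Let $N^\epsilon_t$ be the MCF of entire graphs $y=u^\epsilon(x,t)/\epsilon$ with $u^\epsilon(\cdot,0)=u_0$. It is smooth for all time, with bounded derivatives on bounded time intervals \cite{EH}, and $u^\epsilon\to u$ locally uniformly \cite{ES}. On a bounded time interval, comparison with spheres shows that $u^\epsilon\to2$ as $|x|\to\infty$ and that $|u^\epsilon-2|\le C\epsilon$ outside a fixed ball. In particular, the convergence to $u$ is uniform there.

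Let $\nu$ point upward, let $\kappa=\sup|\nabla^2u_0|$, and set
\[
\varphi=\frac\kappa\epsilon\langle\nu,e_y\rangle=\frac{\kappa}{\sqrt{\epsilon^2+|\nabla u^\epsilon|^2}}.
\]
Then $w=u^\epsilon_t/\kappa$. At points where $\nabla u^\epsilon=0$, we have $B=\nabla^2u^\epsilon/\kappa$.

\begin{Lem}
The flows $N^\epsilon$ are admissible, with $\Lambda_0$ independent of $\epsilon$.
\end{Lem}

\begin{proof}
In collar coordinates, the non-flat part of $N^\epsilon_0$ is the product of $M_0$ and a monotone plane curve. Its area ratios are therefore bounded independently of $\epsilon$, and monotonicity gives the entropy bound. At $t=0$, \eqref{e:two} is Taylor's theorem for $u_0$.

Andrews \cite[Remarks (3) and (7)]{A} showed that \eqref{e:two} is preserved when $\varphi$ is any positive Jacobi field, with no condition on the sign of $H$. His maximum principle applies to our noncompact graphs. Indeed, the derivatives of $u^\epsilon$ decay at infinity, so the ratio of the left side of \eqref{e:two} to the right side tends to zero as $p\to\infty$, uniformly in $q$.
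\end{proof}

Suppose that $\epsilon_i\to0$ and $s_i\to s\in(-1,1)$. After translating $N^{\epsilon_i}$ vertically by $-s_i/\epsilon_i$, it is given by $u^{\epsilon_i}(x,t)=s_i+\epsilon_iy$. Thus:
\begin{itemize}
\item[(G1)] The initial hypersurfaces converge smoothly to $M_s\times\RR$.
\item[(G2)] If $s$ is ordinary, then in $\{t>0\}$ the spacetime tracks converge locally in the Hausdorff sense to $\cT_s\times\RR$.
\end{itemize}
For (G2), note that $u-s$ takes both signs near each point of $\cT_s$, and use the intermediate value theorem.

A \emph{limit flow} is a Brakke flow limit of admissible flows with a uniform entropy bound. We use the following standard consequences of monotonicity and of White's regularity theorem \cite{I,W1,W2}.
\begin{itemize}
\item[(L1)] Away from the initial time, spacetime supports converge, and $\Theta\ge1$ on the support.
\item[(L2)] In a full spacetime neighborhood of a point of Gaussian density one, the convergence is smooth and has multiplicity one.
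\item[(L3)] The complement of the support is the disjoint union of two open sets, the limits of the two sides. They lie on opposite sides near each point of density one.
\item[(L4)] If $\Theta(0,L_i)-\Theta(0,1/L_i)\to0$ with $L_i\to\infty$, then for $t<0$ the limit is $\sqrt{-t}\,V$, where $V$ is an $F$-stationary integral varifold.
\end{itemize}

\section{Curvature bounds from a Jacobi field}

In this section and the next, constants may depend on $m$ and $\Lambda_0$.

\begin{Lem}\label{l:reg}
There is $\sigma>0$ with the following property. Let $X=(p,t)$ lie on an admissible flow that is defined on $[t-r^2,t]$, where $r\le v(X)$. Then in $B_{\sigma r}(p)$, at all times within $\sigma^2r^2$ of $t$ at which it is defined, the flow is a single graph with small gradient and $|\nabla^\ell A|\le C_\ell\,r^{-1-\ell}$.
\end{Lem}

\begin{proof}
By the entropy bound, Gaussian areas are uniformly continuous in the center and the scale. By White's theorem \cite{W2}, it is therefore enough to prove the following. If $X_i=(0,0)$ lies on an admissible flow defined on $[-1,0]$ and $a_i=\varphi(X_i)\to0$, then $\Theta(X_i,1)\to1$.

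Let $N_i$ be the slice at time $-1$, let $\rho=(4\pi)^{-m/2}e^{-|p|^2/4}$, and let $G_i=N_i\cap\{\varphi\le a_i^{1/3}\}$. The function $\exp(-a_i^{-2/3}\varphi)$ is a bounded subsolution of the heat equation. The weighted monotonicity formula gives
\begin{equation}\label{e:mass}
\int_{G_i}\rho\ge\exp(-a_i^{1/3})-\Lambda_0\exp(-a_i^{-1/3})=1-o(1).
\end{equation}

By \eqref{e:two}, on bounded sets $N_i$ lies within $o(1)$ of its tangent plane at any point of $G_i$. Two of these planes cannot make a definite angle. Otherwise $N_i$ would lie within $o(1)$ of a plane of codimension two, and the area bounds would contradict \eqref{e:mass}. Pass to a subsequence and let $R_i\to\infty$ slowly. Then the tangent planes along $G_i'=G_i\cap B_{R_i}$ become uniformly parallel to a linear hyperplane $\Pi$. If $\pi$ is the orthogonal projection to $\Pi$, then \eqref{e:two} gives
\begin{equation}\label{e:cone}
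|q-g|\le2\,|\pi q-\pi g|\qquad\text{for }g\in G_i',\ q\in N_i\cap B_{R_i}.
\end{equation}
So $\pi$ is injective on $G_i'$, with Jacobian tending to one, and hence $\int_{G_i'}\rho\le1+o(1)$. By \eqref{e:mass}, the set $\Pi\setminus\pi(G_i')$ has measure $o(1)$ in each bounded set.

It remains to show that $N_i\setminus G_i'$ has area $o(1)$ in each bounded set. For $q$ in this set, let $\ell(q)=\operatorname{dist}(q,G_i')$. By \eqref{e:cone}, the disk $D_q\subset\Pi$ with center $\pi q$ and radius $\ell(q)/2$ misses $\pi(G_i')$. In particular, $\ell\to0$ uniformly on bounded sets.

Choose disjoint balls $B_{5\ell(q_a)}(q_a)$ whose fivefold dilates cover the set. The disks $D_{q_a}$ are disjoint. Indeed, suppose that two of them meet, with $\ell(q_b)\le\ell(q_a)$, and let $g\in G_i'$ be nearest to $q_a$. Then \eqref{e:cone} gives $|q_b-g|\le4\ell(q_a)$, so $|q_a-q_b|\le5\ell(q_a)$, which is impossible. The area in question is thus at most
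\[
C\sum_a\ell(q_a)^m\le C\sum_a|D_{q_a}|=o(1).\qedhere
\]
\end{proof}

The next lemma carries curvature from small scales to scale one. The point is that it stays within a bounded distance, however small the initial scale is. Write $\lambda_1(B)$ for the least eigenvalue of $B$.

\begin{Lem}\label{l:up}
Let $f$ be $w$ or $-\lambda_1(B)$. Given $c>0$, there is $C_1$ with the following property. Let $0<\beta\le c/C_1$, $\eta\ge0$ and $K=C_1+1+\eta/\beta$. Let $X_0=(p_0,t_0)$ lie on an admissible flow defined on $[t_0-K^2-1,t_0]$. Suppose that
\[
v(X_0)\le1,\qquad f(X_0)\ge2c,\qquad f\le f(X_0)+\eta\ \text{ on }P(X_0,K)\cap\{v\le1\}.
\]
Then there is $Y\in P(X_0,K)$ with $v(Y)=1$ and $f(Y)\ge f(X_0)-C_1\beta$.
\end{Lem}

\begin{proof}
Set $\cD=\Delta+2\nabla_{\nabla\log\varphi}-\partial_t$. The quotient rule gives
\[
\cD B=0,\qquad\cD|B|^2=2|\nabla B|^2,\qquad\cD v=|B|^2/v.
\]
Consider the points of $P(X_0,K)$ where $f\ge c$ and $v\le1$. At these points $|B|\ge c/m$, and Lemma \ref{l:reg} gives $|\nabla A|\le Cv^{-2}$. Since $\nabla B=v\nabla A-\nabla\log\varphi\otimes B$, we get
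\[
|\nabla\log\varphi|\le\frac mc\Big(|\nabla B|+\frac Cv\Big).
\]
Define
\[
\Psi=\sqrt{1+|p-p_0|^2}+(t_0-t)+a(1-v)+(m-|B|^2).
\]
At the points under consideration, each of the four terms is nonnegative and
\[
\cD\Psi\le m+1+\frac{2m}c|\nabla B|-2|\nabla B|^2+\Big(\frac{2mC}c-\frac{ac^2}{m^2}\Big)\frac1v.
\]
Fix $a=a(c)$ so large that $\cD\Psi<0$, and set $C_1=a+m+2$. Then $\Psi(X_0)<C_1$.

Let $Y$ maximize $f-\beta\Psi$ on the compact set $\{t\le t_0,\ f\ge c,\ v\le1,\ \Psi\le K\}$. Comparison with $X_0$ gives
\[
f(Y)>f(X_0)-C_1\beta\ge c,\qquad\Psi(Y)<C_1+\eta/\beta<K.
\]
If $v(Y)<1$, then $Y$ is a maximum in a backward neighborhood, so $\cD(f-\beta\Psi)\le0$ at $Y$. For $f=-\lambda_1(B)$, we replace $f$ here by $-B(e,e)$, where $e$ is a least eigenvector at $Y$ extended by parallel transport. Since $\cD B=0$ and $\cD\Psi<0$, this is a contradiction.
\end{proof}

\section{Blow downs}

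Given a point $X$ on an admissible flow and $r\ge v(X)$, set
\[
E(r)=P(X,r)\cap\{v\le r\},\qquad W(r)=\max_{E(r)}w.
\]
Like $\Theta(X,r)$, the function $W(r)$ is bounded and nondecreasing. We show that the flow is nearly cylindrical wherever both are nearly constant. We use the classification in \cite{CM1}: a smooth complete embedded self-shrinker with polynomial volume growth and $H\ge0$ is a hyperplane or a cylinder $\SS^j\times\RR^{m-j}$.

\begin{Pro}\label{p:down}
Let $X_i=(0,0)$ lie on admissible flows defined on $[-L_i^2,0]$, with $L_i\to\infty$. Suppose that $w(X_i)\ge c>0$, $v(X_i)\le1/L_i$, and
\[
\Theta(X_i,L_i)-\Theta(X_i,1/L_i)\to0,\qquad W_i(L_i)-W_i(1/L_i)\to0.
\]
Then:
\begin{enumerate}
\item A subsequence converges on $\{t<0\}$, smoothly and with multiplicity one, to a shrinking $\SS^j\times\RR^{m-j}$ with $1\le j\le m-1$. Its axis contains $e_y$, and $\nu$ points inward.
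\item Along this subsequence, $\liminf_i\min_{E_i(1)}\lambda_1(B)\ge0$.
\end{enumerate}
\end{Pro}

\begin{proof}
By (L4), we may assume that the flows converge to $\sqrt{-t}\,V$ and that $W_i(L_i)\to w_*\ge c$. Apply Lemma \ref{l:up} to $w$, starting from a point where $W_i(1/L_i)$ is attained, with
\[
\eta=\beta=\max\{W_i(L_i)-W_i(1/L_i),\,1/L_i\}.
\]
Then $K$ is independent of $i$. We get points $Y_i$ with $v(Y_i)=1$ and $w(Y_i)\to w_*$, and we may assume that they converge to a point $Y$ at time $t_Y\le0$. By Lemma \ref{l:reg}, the convergence is smooth with multiplicity one in a backward neighborhood of $Y$.

Let $\Sigma$ be the component of the multiplicity one regular set of $V$ whose track contains this neighborhood. Let $\mathcal S$ be the part of that track with $t<t_Y$. The flows converge smoothly along $\mathcal S$ by (L2). Since $\varphi_i(Y_i)=1$, the Harnack inequality shows that a subsequence of the $\varphi_i$ converges on $\mathcal S$ to a Jacobi field $\varphi\ge0$.

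Consider the Jacobi fields $J_i=W_i(L_i)\varphi_i-H_i$. In $P(X_i,L_i)$ we have $J_i\ge0$ where $v\le L_i$, and $J_i\ge-m/L_i$ elsewhere. Hence $J=w_*\varphi-H\ge0$ on $\mathcal S$.

In a fixed backward neighborhood of $Y_i$, we have $H_i\ge c/2$. So $v\le2m/c$ and $J_i\ge0$ there. Since $J_i(Y_i)\to0$, the Harnack inequality gives $J=0$ at points of $\mathcal S$ near $Y$. By the strong maximum principle,
\[
H=w_*\varphi\ge0\qquad\text{on }\mathcal S,
\]
and $H$ is not identically zero.

The self-shrinker equation gives $|H|\le|p|/2$ on $\Sigma$. Therefore $\varphi$ is bounded on bounded subsets of each slice of $\mathcal S$. Applied to the approximating flows, Lemma \ref{l:reg} now shows that every point in the closure of $\Sigma$ is a regular point of $V$ of multiplicity one. So $\Sigma$ is complete and properly embedded. By the classification, it is a cylinder $\{|p'|^2=2j\}$ with $j\ge1$, where $p'$ is the projection to some $\RR^{j+1}$, and $\nu$ points inward. Since $\langle\nu,e_y\rangle\ge0$, the axis contains $e_y$.

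The parts of $V$ inside and outside of $\Sigma$ have supports disjoint from $\Sigma$. So each of them is $F$-stationary:
\[
\int\Big(\operatorname{div}_TZ-\tfrac12\langle p,Z\rangle\Big)e^{-|p|^2/4}=0
\]
for vector fields $Z$ of polynomial growth. Inside, take $Z=p'$. The integrand is positive, since $\operatorname{div}_TZ\ge j>|p'|^2/2$. Outside, take $Z=p'/|p'|$. The integrand is negative, since $\operatorname{div}_TZ\le j/|p'|<|p'|/2$. Both parts therefore vanish, and (1) follows from (L1) and (L2).

Suppose that $\lambda_1(B)\le-2c_1<0$ at a point of $E_i(1)$ for infinitely many $i$. Apply Lemma \ref{l:up} to $-\lambda_1(B)$, with $\eta=2$ and $\beta=c_1/C_1$. We get points at bounded distance where $v=1$ and $\lambda_1(A)\le-c_1$. By Lemma \ref{l:reg}, there are nearby points, a definite time earlier, where $\lambda_1(A)\le-c_1/2$. This contradicts (1).
\end{proof}

Say that a flow is \emph{$\eta$-cylindrical} at $X$ at scale $r$ if the following holds after translating $X$ to the origin and dilating by $1/r$. In $B_{1/\eta}\times[-1/\eta,-\eta]$, the flow is a single graph, with $C^{[1/\eta]}$ norm at most $\eta$, over a cylinder as in (1). Moreover, $\Theta(X,r)$ is within $\eta$ of the entropy of that cylinder.

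\begin{Cor}\label{c:most}
Given $c,\eta>0$, there is $N$ with the following property. Let $X=(p,t)$ lie on an admissible flow defined on $[0,t]$, with $w(X)\ge c$. Then the flow is $\eta$-cylindrical at $X$ at all but $N$ of the scales $2^l\in[v(X),\sqrt t\,]$, $l\in\mathbf Z$.
\end{Cor}

\begin{proof}
By Proposition \ref{p:down}, there is $L$ such that the flow is $\eta$-cylindrical at scale $r$ whenever $[r/L,Lr]\subset[v(X),\sqrt t\,]$ and both $\Theta$ and $W$ increase by at most $1/L$ on this interval. Both functions are monotone and bounded, so this fails for a bounded number of dyadic $r$.
\end{proof}

Reflecting $y$ to $-y$ preserves admissibility and changes the sign of $B$. The results of this section therefore also apply when $w\le-c$, with the opposite orientation.

\section{Generic extinction}

\begin{proof}[Proof of Theorem \ref{t:der}]
By \eqref{e:speed} and the mean value theorem, there are $c>0$, $\epsilon_i\to0$ and $(x_i,t_i)\to X$ with $|u^{\epsilon_i}_t(x_i,t_i)|\ge c\kappa$. Let $X_i$ be the corresponding points on the graphs, and translate vertically so that they have height zero. Then $|w(X_i)|\ge c$, and (G1) and (G2) apply.

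If $v(X_i)$ were bounded below along a subsequence, then Lemma \ref{l:reg} and (G2) would show that $X$ is regular. So $v(X_i)\to0$.

Fix $\eta$ and apply Corollary \ref{c:most}. After passing to a subsequence, at most $N$ dyadic scales below $\sqrt t$ are exceptional for infinitely many $i$. By (G2), at every sufficiently small dyadic scale about $X$, the set $\cT_s\times\RR$ is a small graph over a shrinking cylinder whose axis contains $e_y$. Since $\eta$ is arbitrary, $X$ is round.

The cylinders here are $\SS^j\times\RR^{m-j}$ with $j\le n$. By (G1) and monotonicity,
\[
F_{x,t}(M_s)=\lim_i\Theta(X_i,\sqrt{t_i})\ge\lambda(\SS^n)-\eta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ext}]
For a closed rational ball $D\subset\RR^{n+1}$ and a rational $b>0$, define
\[
\tau_{D,b}(s)=\sup\big(\{0\}\cup\{t\in[0,b]:\min_Du(\cdot,t)\le s\}\big).
\]
Define similar functions with $\max_Du(\cdot,t)\ge s$. These are countably many monotone functions. So almost every $s$ is ordinary and is a point where all of them are differentiable. Fix such an $s$.

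Let $X=(x,t)\in\cT_s$ be terminal. It is not regular, since a smooth flow continues forward in time. Choose $D\ni x$ and $b>t$ so that $D\times(t,b]$ misses $\cT_s$. We may assume that $u>s$ on this set, the other case being symmetric. Then $\tau_{D,b}(s)=t$. By differentiability, there is $C$ with $\tau_{D,b}(s+h)<t+Ch$ for small $h>0$. Hence
\[
u(x,t+Ch)>s+h=u(x,t)+h.
\]
This gives \eqref{e:speed}, and Theorem \ref{t:der} applies.
\end{proof}

The proof also gives $F_{x,t}(M_s)\ge\lambda(\SS^n)$ at these points. This recovers the lower bound of \cite{BW1,Z}, in the following form that we need below.

\begin{Cor}\label{c:weak}
If $j\ge1$ and $\Omega\subset\RR^{j+1}$ is a nonempty bounded open set of finite perimeter, then its perimeter measure has entropy at least $\lambda(\SS^j)$.
\end{Cor}

\begin{proof}
By mollification, choose smooth domains $\Omega_i$ whose perimeter measures converge to that of $\Omega$. We can arrange that they lie in a fixed ball and contain a fixed ball. After replacing $\partial\Omega_i$ by a nearby generic leaf, a last point $(x_i,t_i)$ of its flow satisfies $F_{x_i,t_i}(\partial\Omega_i)\ge\lambda(\SS^j)$. By comparison with the two balls, $(x_i,t_i)$ stays in a compact subset of $\{t>0\}$. Now pass to the limit.
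\end{proof}

\section{Low entropy flows}\label{s:low}

From now on $n\ge2$. We first show that below the entropy of $\SS^{n-1}\times\RR$, no small piece can split off from the flow.

\begin{Lem}\label{l:def}
Let $\epsilon_i\to0$ and let $(x_i,t_i)$ be points with $t_i$ bounded, at which
\[
u^{\epsilon_i}\to s\in(-1,1),\qquad\nabla u^{\epsilon_i}=0,\qquad|u^{\epsilon_i}_t|\ge c>0.
\]
If $\lambda(M_s)<\lambda(\SS^{n-1})$, then $\nabla^2u^{\epsilon_i}(x_i,t_i)$ is definite for large $i$.
\end{Lem}

\begin{proof}
Suppose not. We may assume that $u^{\epsilon_i}_t\ge c$ and $(x_i,t_i)\to(x,t)$. Let $X_i$ be the points on the graphs. By (G1) and pseudolocality \cite{INS}, the curvature near $X_i$ is bounded for a short time. Since $H(X_i)\ge c/\epsilon_i$, we have $t>0$.

Dilate about $X_i$ by $\kappa/\epsilon_i$. Then $\varphi=\langle\nu,e_y\rangle\le1$, with equality at the origin. By \eqref{e:two}, a subsequence converges smoothly to an embedded ancient flow with bounded curvature. Let $N$ be the component through the origin. If $\varphi$ vanished at a point of $N$, it would vanish at all earlier times, and then identically by uniqueness. So $N$ is admissible, and $w(0)>0$.

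The functions $\Theta(0,r)$ and $W(r)$ of $N$ converge as $r\to\infty$, and every point of $N$ lies in $E(r)$ for large $r$. Proposition \ref{p:down} thus shows that $A\ge0$ on $N$, and that $N$ has a blow down $\SS^j\times\RR^{m-j}$ whose axis contains $e_y$.

By assumption, $A$ is not definite at the origin, so it has a kernel there. By Hamilton's strong maximum principle \cite{H}, $N$ splits off a fixed line at all sufficiently negative times. This line is not vertical, since $\varphi>0$. So the axis has dimension at least two, and $j\le n-1$. Monotonicity and (G1) give
\[
\lambda(\SS^{n-1})\le\lim_i\Theta(X_i,\sqrt{t_i})=F_{x,t}(M_s),
\]
which is a contradiction.
\end{proof}

\begin{Lem}\label{l:ball}
Let $s$ be ordinary, let $M_s$ be connected, and suppose that $\lambda(M_{s'})<\lambda(\SS^{n-1})$ for all $s'$ near $s$. Let $D$ be a closed ball and $t_1>0$. If $\cT_s$ meets $D\times\{t_1\}$ but not $\partial D\times\{t_1\}$, then $\cT_s\cap\{t>t_1\}$ lies in $D\times\RR$.
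\end{Lem}

\begin{proof}
Fix $t'>0$, and let $U^-$ and $U^+$ be the sets where $u<s$ and $u>s$ in the slab $0\le t\le t'$. We claim that each point of $U^\pm$ can be joined in $U^\pm$ to the slice $t=0$. We also claim that each $n$-cycle in $U^\pm$ is homologous in $U^\pm$ to a cycle in that slice. We treat $U^-$; the other case is symmetric.

A given compact subset of $U^-$ lies in $\{u<s-3a\}$ for all small $a>0$. Fix such an $a$. For small $\epsilon$, set
\[
g=u^\epsilon-s+a'+a\,t/t',
\]
where $a'\in(a,\frac32a)$ is chosen so that zero is a regular value of $g$. Then $\mathcal G=\{g\le0\}$ contains the compact set and lies in $U^-$.

Consider the sets $\mathcal G\cap\{t\le\tau\}$ as $\tau$ increases. Near a point of $\{g=0\}$ where $\nabla g\ne0$ or $g_t>0$, there is a vector field $-\partial_t+Z$, with $Z$ spatial, along which $g$ decreases. At the remaining points, $\nabla u^\epsilon=0$ and
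\[
\Delta u^\epsilon=u^\epsilon_t<-a/t'.
\]
By Lemma \ref{l:def}, $\nabla^2g$ is negative definite at all of these points once $\epsilon$ is small. So there are finitely many of them, and passing one attaches a cell of dimension $n+1$. Up to homotopy, $\mathcal G$ is thus its initial slice with $(n+1)$-cells attached. This proves both claims.

The sphere $\partial D$ misses $\cT_s$ at all times near $t_1$, so it stays on one side. Since $s$ is ordinary, there are times $t'$ arbitrarily close to $t_1$ at which $D$ contains a point of the opposite side. By the claims, $\partial D\times\{t'\}$ is homologous on its own side to a cycle $z$ at time zero. Also, any point $q$ of the opposite side at time $t'$ is joined on that side to a point $q_0$ at time zero.

The homology and the path are disjoint, so the winding number of $\partial D$ about $q$ equals that of $z$ about $q_0$. Both sides of $M_s$ are connected, so this number does not depend on $q$. Hence $D$ contains the whole of the opposite side at time $t'$, and that side must be the bounded one, $\{u<s\}$. By the comparison principle, $\{u<s\}$ stays in $D$ afterward. Its closure contains $\cT_s$, and the lemma follows.
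\end{proof}

The next proposition says that the flow cannot retreat faster than the parabolic rate.

\begin{Pro}\label{p:stay}
Given $\Lambda<\lambda(\SS^{n-1})$, there is $\theta_0>0$ with the following property. Let $s$ be ordinary, let $M_s$ be connected, and suppose that $\lambda(M_{s'})\le\Lambda$ for all $s'$ near $s$. If $x\in M_s$, $M_s\not\subset B_{4r}(x)$ and $0<\theta\le\theta_0$, then $\cT_s$ meets $\overline B_{4r}(x)\times[\theta r^2,4\theta r^2]$.
\end{Pro}

\begin{proof}
Suppose that this fails for a sequence of examples with $r=1$ and $\theta\to0$. We omit the index. By (G1), (G2) and (L1), each $\cT_s\times\RR$ is the support of a limit flow with entropy at most $\Lambda$.

Set $x_1=x$ and choose $x_2\in M_s$ with $|x_2-x|=3$. For $l=1,2$, let $X_l=(z_l,t_l)$ maximize
\[
t-2\theta|z-x_l|^2\qquad\text{over }\cT_s\cap\big(\overline B_1(x_l)\times[0,4\theta]\big).
\]
The maximum is positive, because the flow is smooth for a short time. Hence $0<t_l<\theta$ and $2\theta|z_l-x_l|^2<t_l$. In particular, $X_l$ is an interior point. Nearby points $(z,t)\in\cT_s$ satisfy
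\begin{equation}\label{e:gone}
t-t_l\le4\sqrt{\theta t_l}\,|z-z_l|+2\theta|z-z_l|^2.
\end{equation}

By monotonicity, we can choose scales $\rho_l$ with $\sqrt{\theta t_l}\ll\rho_l\ll\sqrt{t_l}$ at which (L4) applies at $X_l$. Dilating by $1/\rho_l$ gives a nonzero limit flow with entropy at most $\Lambda$, which equals $\sqrt{-t}\,V$ for $t<0$. Its support is invariant in the direction $e_y$. By \eqref{e:gone}, its support lies in $\{t\le0\}$.

We claim that the support of $V$ is the product of a compact set and $\RR e_y$. Suppose not. By self-similarity, the support of the flow then contains a point $(e,0)$, where $e\perp e_y$ is a unit vector. A tangent flow at this point has all the properties just listed, and its support is also invariant in the direction $e$. Repeating this, we reach such a flow for which the support of $V$ is $K\times\RR^{m-j}$, with $K\subset\RR^{j+1}$ compact and $0\le j\le n-1$. Since $\Lambda<2$, the multiplicity is one almost everywhere.

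If $j=0$, then $V$ is a hyperplane through the origin. By (L2), the flow continues past $t=0$, which is impossible. If $j\ge1$, then $K$ has a regular point by Allard's theorem. By (L3), the complement of $K$ is disconnected, so it has a bounded component. The perimeter measure of that component is at most $j$-dimensional Hausdorff measure on $K$. Corollary \ref{c:weak} gives $\Lambda\ge\lambda(\SS^j)\ge\lambda(\SS^{n-1})$, which is again impossible. This proves the claim.

By the claim and (L1), far along the sequence there is a ball $D_l$ about $z_l$, of radius $O(\rho_l)=o(1)$, that satisfies the hypothesis of Lemma \ref{l:ball} at some time before $t_l$. We may assume that $t_1\le t_2$. Then that lemma gives $z_2\in D_1$. This contradicts $|z_1-z_2|\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:area}]
Foliate a collar of $M=M_0$. Entropy is continuous under smooth deformations of a closed hypersurface. So, after increasing $\Lambda$ slightly, Proposition \ref{p:stay} applies to all ordinary $s$ near zero.

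Let $x\in M_s$ and $8r<\operatorname{diam}M_s$, and let $(z,t)$ be the point given by the proposition. By (L1) and monotonicity,
\[
1\le F_{z,t}(M_s)\le(4\pi\theta r^2)^{-n/2}\,|M_s\cap B_{5r}(x)|+\int_{M_s\setminus B_r(z)}(4\pi t)^{-n/2}e^{-\frac{|\cdot-z|^2}{4t}}.
\]
By the entropy bound, the last term is at most $\frac12$ if $\theta=\theta(n,\Lambda)$ is small. Now let $s\to0$ and adjust the constant.
\end{proof}

\section{Proof of the stability theorem}\label{s:stab}

Let $M=\partial\Omega$ be as in Theorem \ref{t:stab}, and let $\eta>0$ be a small constant depending on $n$. By \eqref{e:wang}, if $\delta_0$ is small, then after a similarity $M$ is within Hausdorff distance $\eta$ of the unit sphere. We may also assume that $\lambda(M)\le\Lambda$ for a fixed $\Lambda<\lambda(\SS^{n-1})$.

\subsection{Normalization}
We claim that $\Omega\supset B_{1-\eta}$ if $\eta$ is small. Otherwise $\Omega$ lies in the thin annulus. Take a sequence of such examples with $\eta\to0$, and replace each by a nearby ordinary leaf. By comparison with spheres, the regions $\{u\le s\}$ collapse to the flow of the unit sphere. By Proposition \ref{p:stay}, the resulting limit flow has a point in its support at a small positive time. Its tangent flows there are supported in a hyperplane, so the density is one because $\Lambda<2$. By (L3), the regions $\{u<s\}$ then have a nonempty open limit. This is a contradiction.

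We may therefore assume, after multiplying $\eta$ by a constant, that
\[
B_{1-\eta}\subset\Omega\subset B_{1+\eta},\qquad|\Omega|=|B_1|,\qquad\int_\Omega x=0.
\]
Write $x=r\omega$ with $\omega$ in the unit sphere $S^n$, and let $\nu$ be the outward normal of $M$. Set
\[
\nu_r=\langle\nu,\omega\rangle,\qquad\mathcal E=\int_M(1-\nu_r).
\]
The entropy bound gives $\mathcal E\le C$.

Almost every ray meets $M$ transversally, at radii $r_1<\dots<r_{2a+1}$ with $a=a(\omega)\ge0$. The signs of $\nu_r$ at these points are $+,-,\dots,+$, and we write $\sum^\pm$ for sums with these signs. The area formula gives $\int_{S^n}a\le C\mathcal E$. Define
\[
f(\omega)=\sum\nolimits^\pm(r_l-1)=\int_0^\infty(1_\Omega-1_{B_1})(r\omega)\,dr,
\]
so that $|f|\le\eta$. Norms below are taken on $S^n$.

\subsection{The deficit controls the tilt}
Comparing $F_{0,1/(2n)}(M)$ with $\lambda(M)$ gives
\[
\int_Me^{-n(r^2-1)/2}\le|S^n|(1+\delta).
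\]
The function $G(r)=r^ne^{-n(r^2-1)/2}$ equals $1-n(r-1)^2+O(|r-1|^3)$. Hence
\[
\int_Me^{-n(r^2-1)/2}\,\nu_r=\int_{S^n}\sum\nolimits^\pm G(r_l)\ge|S^n|-(n+C\eta)\|f\|_2^2-C\eta^2\mathcal E.
\]
Subtracting, we get
\begin{equation}\label{e:def}
|S^n|\,\delta\ge(1-C\eta)\,\mathcal E-(n+C\eta)\|f\|_2^2.
\end{equation}

For $\psi\in W^{2,p}(S^n)$ with $p>n$, apply the divergence theorem on $\Omega\setminus B_{1/2}$ to the vector field $r^{1-n}\nabla\psi(\omega)$. This gives
\[
\int_{S^n}f\,\Delta\psi=\int_Mr^{1-n}\langle\nu,\nabla\psi\rangle.
\]
The part of $\nu$ orthogonal to $\omega$ has squared length at most $2(1-\nu_r)$. Writing $1=\nu_r+(1-\nu_r)$, we also have
\[
\int_M|\nabla\psi|^2\le(1+C\eta)\|\nabla\psi\|_2^2+\mathcal E\,\|\nabla\psi\|_\infty^2.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{e:test}
\Big|\int_{S^n}f\,\Delta\psi\Big|\le(1+C\eta)\sqrt{2\mathcal E}\,\|\nabla\psi\|_2+C\mathcal E\,\|\nabla\psi\|_\infty.
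\end{equation}

Write $f=f_0+f_1$, where $f_0$ is the projection to the spherical harmonics of degree at most one. The normalization of the volume and the barycenter gives
\[
\|f_0\|_\infty\le C(\|f\|_2^2+\eta^2\mathcal E)\le C\eta\,(\|f\|_2+\sqrt{\mathcal E}).
\]
Solve $-\Delta\psi=f_1$. Then $\|\nabla\psi\|_2^2\le\|f_1\|_2^2/(2n+2)$ and $\|\nabla\psi\|_\infty\le C\eta$. Inserting this in \eqref{e:test}, and adding back $f_0$, gives
\[
\|f\|_2^2\le\Big(\frac1{n+1}+C\eta\Big)\mathcal E.
\]
Since $n/(n+1)<1$, it follows from \eqref{e:def} that for small $\eta$
\begin{equation}\label{e:tilt}
\mathcal E+\|f\|_2^2\le C\delta.
\end{equation}

\subsection{The tilt controls the height}
Let $h=\max_M|r-1|$. Every ray meets $M$, so $d(M)\le h$. If $\mathcal E\ge c_0h^n$ for a small fixed $c_0$, then \eqref{e:tilt} completes the proof. So assume that $\mathcal E<c_0h^n$.

By Theorem \ref{t:area}, the part of $M$ where $|r-1|\ge h/2$ has area at least $c\,h^n$. The part of $M$ on rays with $a\ge1$ has area at most $C\mathcal E$. If $c_0$ is small, there is therefore a set $Q\subset S^n$ of measure $c_1h^n$ on which $|f|\ge h/2$.

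Let $\chi=\operatorname{sign}(f)\,1_Q$, and let $-\Delta\psi$ be $\chi$ minus its mean. The mean of $f$ is at most $C\sqrt{\mathcal E}\le h/4$ in absolute value. So the left side of \eqref{e:test} is at least $c_1h^{n+1}/4$. The standard bounds for the Green's function of $S^n$ give
\[
\|\nabla\psi\|_\infty\le Ch,\qquad
\|\nabla\psi\|_2^2\le\begin{cases}Ch^{n+2}&\text{if }n\ge3,\\ Ch^4\log(1/h)&\text{if }n=2.\end{cases}
\]
Now \eqref{e:test} yields $h^n\le C\mathcal E$ for $n\ge3$, and $h^2/\log(1/h)\le C\mathcal E$ for $n=2$. With \eqref{e:tilt}, this proves both estimates in Theorem \ref{t:stab}.

\subsection{Optimality}
Let $\varrho$ be the distance to a point of $S^n$, and let $M$ be the normal graph of a function $f_h$. For $n\ge3$, take $f_h=\epsilon h\,\zeta(\varrho/h)$, where $\zeta$ is a cutoff function and $\epsilon$ is small and fixed. For $n=2$, take a smoothing of
\[
h\,\min\Big\{1,\ \frac{\log_+(\sqrt h/\varrho)}{\log(1/\sqrt h)}\Big\}.
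\]
In both cases $d(M)\ge c\,h$ and $|\nabla f_h|$ is small.

For $t_0$ below a fixed small constant, all $F_{x_0,t_0}(M)$ are less than $\lambda(\SS^n)$, since $M$ is nearly flat at those scales. For larger $t_0$, they differ from the values for the sphere by at most $C\int(|f_h|+|\nabla f_h|^2)$. So $\delta\le Ch^n$ for $n\ge3$, and $\delta\le Ch^2/\log(1/h)$ for $n=2$. Neither rate can be improved. \qed

\end{document}
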